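\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\nn}{\mathbf n}\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cU}{\mathcal U}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\tr}{tr}
\title{The spherical carousel and spin superdiffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that spin transport in the integrable classical Heisenberg chain is superdiffusive, with the Kardar--Parisi--Zhang exponent. In equilibrium at zero magnetization, at any positive or infinite temperature, the spin that crosses a bond in time $t$ has variance $t^{2/3}$, up to powers of $\log t$.

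We treat the spin configuration as the driving path of a carousel on the sphere. The associated Dirac operator is not self-adjoint, and subharmonicity takes the place of oscillation theory. The exponent comes from a maximum principle in the plane of the spectral parameter.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsubsection*{Spin transport in integrable magnets}

Conserved quantities in integrable systems are expected to spread ballistically, or diffusively when a symmetry prevents this. Integrable spin chains with full rotational symmetry appear to do neither. Simulations indicate that at zero magnetization spin spreads over a distance $t^{2/3}$ in time $t$, as in the Kardar--Parisi--Zhang class. See Ljubotina, \v Znidari\v c and Prosen (2017) for the quantum Heisenberg chain, and Prosen and \v Zunkovi\v c (2013), Das, Kulkarni, Spohn and Dhar (2019) and Krajnik and Prosen (2020) for classical chains. The exponent has been measured with cold atoms (Wei et al., 2022), and it is conjectured for all integrable chains with a continuous nonabelian symmetry (Ilievski et al., 2021). Bulchandani, Gopalakrishnan and Ilievski (2021) survey the subject. Its basic mathematical problem is the following.
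\[
\text{\it Can the exponent $2/3$ be derived from the equations of motion?}
\]
We give such a derivation for the standard classical model.

\subsubsection*{The Ishimori chain}

The chain of Ishimori (1982), also found by Haldane and by Sklyanin and known as the lattice Landau--Lifshitz model, consists of unit vectors $S_n\in\R^3$, $n\in\Z$, evolving by
\begin{equation}\label{chain}
\dot S_n=J_{n-1}-J_n,\qquad J_n=\frac{2\,S_n\times S_{n+1}}{1+S_n\cdot S_{n+1}} .
\end{equation}
Its Hamiltonian is $-2\sum_n\log\frac{1+S_n\cdot S_{n+1}}2$. The Gibbs measure at inverse temperature $\beta\ge0$ is the stationary random walk on the sphere whose transition density with respect to the uniform law is
\begin{equation}\label{kernel}
\nu\Big(\frac{1+S\cdot S'}{2}\Big)^{\nu-1},\qquad \nu=1+2\beta .
\end{equation}
An \emph{equilibrium solution} is a random $C^1$ solution of \eqref{chain} whose law is invariant under spatial shifts, and which has the Gibbs distribution at each fixed time. For $\beta>0$, Angelopoulos, Killip and Visan (2020) constructed the flow on Gibbs data and proved that it preserves the measure. Section \ref{s:review} has a short existence argument that includes $\beta=0$. We do not need uniqueness.

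The spin that crosses the bond $(0,1)$ by time $t$ is $Q_t=\int_0^tJ_0(s)\,ds$. Its variance would be of order $t$ for ballistic transport and of order $t^{1/2}$ for diffusion.

\begin{theorem}\label{thm:1}
For every $\beta\ge0$ there is a $C$ so that for every equilibrium solution and all $t\ge C$,
\[
t^{2/3}(\log t)^{-C}\le \E|Q_t|^2\le t^{2/3}(\log t)^{C}.
\]
\end{theorem}

The length scale $t^{2/3}$ can also be read off from the spin correlation function $\Gamma(x,t)=\E[S_x(t)\cdot S_0(0)]$. Let
\[
W(\ell,t)=\E\Big|\sum_{n=1}^\ell \big(S_n(t)-S_n(0)\big)\Big|^2
=2\sum_{|x|<\ell}(\ell-|x|)\big(\Gamma(x,0)-\Gamma(x,t)\big).
\]
This should be compared with the variance of the total spin of $\ell$ consecutive sites, which has order $\ell$.

\begin{theorem}\label{thm:2}
For every $\beta\ge0$ there are $C,C'$ so that for every equilibrium solution and all $t\ge C$,
\begin{align*}
W(\ell,t)&\le t^{2/3}(\log t)^{C}&&\text{for all }\ell\ge1,\\
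W(\ell,t)&\ge \ell\,(\log t)^{-C}&&\text{for }\ell=\lfloor t^{2/3}(\log t)^{-C'}\rfloor .
\end{align*}
\end{theorem}

By \eqref{chain} and shift invariance, $W(\ell,t)\le4\E|Q_t|^2$. So it suffices to prove the upper bound of Theorem \ref{thm:1} and the lower bound of Theorem \ref{thm:2}. This is done in Sections \ref{s:upper} and \ref{s:lower}. We do not remove the logarithms or identify a scaling function, and we prove nothing about quantum chains.

\subsubsection*{Solitons and hydrodynamics}

Gopalakrishnan and Vasseur (2019) explained the exponent by a self-consistent argument in generalized hydrodynamics: spin is carried by large, slow quasiparticles. De Nardis, Gopalakrishnan, Ilievski and Vasseur (2020) identified these with classical solitons. Our proof confirms this picture. For quantum chains, Ilievski, De Nardis, Medenjak and Prosen (2018) had used the thermodynamic Bethe ansatz to show that a lower bound on the diffusion constant diverges. Doyon (2022) bounds superdiffusive exponents from below under clustering assumptions. To our knowledge, the exponent has not been proved before for any of these chains.

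The closest rigorous work is that of Aggarwal (2025a,b), who derived the effective velocities of quasiparticles in the Toda lattice from the localization of eigenvectors of its Lax matrix. There the spectrum is real. Here it fills a region of the plane, and we have to follow it down to distance $t^{-1/3}$ from the origin, where the localization length diverges.

\subsubsection*{Spins and carousels}

Valk\'o and Vir\'ag (2017) identify a Dirac operator with a path in the hyperbolic plane. The eigenvalue equation becomes the carousel of Valk\'o and Vir\'ag (2009): a point is rotated about the path at a speed given by the spectral parameter. For the circular $\beta$-ensemble the path is an isotropic random walk, and isotropy reduces the carousel to a one-dimensional Markov chain.

We apply this idea to the isotropic random walk $(S_n)$ on the sphere, with a complex speed $z=a+iy$. The resulting Markov chain gives the Lyapunov exponent $\gamma(z)$ explicitly. The operator is the Lax operator of \eqref{chain}, so there is also a transfer matrix $V(z)$ in the time direction, and its derivative at $z=0$ gives $Q_t$.

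Here is an informal outline. Let $F(z)$ be the logarithmic growth under $V$ of the solution that decays at $+\infty$. The transfer matrix from site $x$ at time $0$ to site $0$ at time $t$ is entire in $z$. So the logarithm of its norm, which is about $|F+x\gamma|$, is subharmonic. As this holds for every $x$, it forces
\[
\Delta F\approx\frac{\Delta\gamma}{\gamma}\,F\approx\frac{2}{y^2}\,F .
\]
The mean of $F$ is close to a multiple of the solution $t\,ay^2$, and the maximum principle bounds its fluctuations by about $t^{2/3}|z|^2$. Both are of order one when $|z|=t^{-1/3}$. This gives $|Q_t|\lesssim t^{1/3}$. For the lower bound we show that eigenvalues slightly larger than $t^{-1/3}$ travel from one interval into a disjoint one. They could not do so if the spin profile stayed the same.

The equation for $F$ is a differential form of the kinetic equation for soliton gases of El and Kamchatnov (2005). The use of subharmonicity for Lyapunov exponents goes back to Craig and Simon (1983), and our block decomposition is in the spirit of Goldstein and Schlag (2001).

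\section{Quick review of the spin chain}\label{s:review}

We fix $\beta$ and an equilibrium solution. Positive constants $c,C$ depend only on $\beta$ and may change from line to line. Objects written without a time argument refer to time $0$.

\subsection{The Gibbs measure}

Let $\cF_x$ be generated by $S_n$, $n\le x$, and put
\[
K_n=\frac{2(S_n+S_{n+1})}{1+S_n\cdot S_{n+1}} .
\]
The following properties are immediate from \eqref{kernel}.
\begin{enumerate}[(A)]
\item The joint law of $(S_n)_{n\le x}$ and $(S_n)_{n>x}$ has density at most $\nu$ with respect to the product of their laws. Each of the two laws is rotation invariant.
\item Rotation invariant functions of the spins in disjoint intervals are independent.
\item The transition laws from any two points are at total variation distance at most $\theta$, for some $\theta<1$.
\item The variables $|K_n|$ are i.i.d., $\PP(|K_n|>u)\le4u^{-2}$, and $|J_n|\le|K_n|$. Also $\E[J_n|\cF_n]=0$ and $\E[K_n|\cF_n]=2S_n$.
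\end{enumerate}

Equilibrium solutions can be obtained from rings. On a ring the flow preserves the energy and the product area measure, so it is a.s.\ global and preserves the Gibbs measure of the ring. As the ring grows, the law of a fixed set of spins converges to the one given by \eqref{kernel}, with uniformly bounded density. Hence $\dot S_n$ and
\[
\tfrac{d}{dt}\log(1+S_n\cdot S_{n+1})=\tfrac12(J_{n-1}-J_{n+1})\cdot K_n
\]
are bounded in $L^{3/2}$. So the paths $S_n$ and $\log(1+S_n\cdot S_{n+1})$ are tight, and every limit is an equilibrium solution.

\subsection{Spinors}

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices and write $\hat A=A\cdot\sigma$, so that $\hat A\hat B=A\cdot B+i(A\times B)\cdot\sigma$. The \emph{direction} of a nonzero $p\in\CC^2$ is the point $\nn(p)=p^*\sigma p/\|p\|^2$ of the unit sphere. We set
\[
\dist(p,q)=\frac{|\det(p,q)|}{\|p\|\,\|q\|}=\frac12|\nn(p)-\nn(q)| .
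\]
Let $e_n$ be a unit vector with $\nn(e_n)=S_n$. Its phase will never matter.

If $\nn(p)$ is uniform and $q$ is fixed, then $\dist(p,q)^2$ is uniform on $[0,1]$. Now suppose that $\nn(p)$ is a rotation equivariant function of the spins on one side of a bond, and that a nonzero vector $q$ and a nonzero matrix $B$ are functions of the spins on the other side. Then (A) gives
\begin{equation}\label{transv}
\PP\big(\dist(p,q)\le u\big)\le\nu u^2,\qquad
\PP\big(\|Bp\|\le u\|B\|\,\|p\|\big)\le\nu u^2 .
\end{equation}

\subsection{The Lax pair}

For $z=a+iy\in\CC$ let
\[
L_n(z)=\exp\big(\tfrac{iz}2\hat S_n\big),\qquad
M_n(z)=-\tfrac i2\big(\sin z\,\hat J_n+(1-\cos z)\hat K_n\big).
\]
The classical zero curvature equation (Faddeev and Takhtajan, 1987) is
\[
\dot L_n=M_nL_n-L_nM_{n-1}.
\]
To check it, put $\zeta=\tan(z/2)$. Then $L_n=\cos(z/2)(1+i\zeta\hat S_n)$ and $M_n=-\frac{i\zeta}{1+\zeta^2}(\hat J_n+\zeta\hat K_n)$. From $K_n\cdot S_n=2$, $J_n\times S_n=K_n-2S_n$ and $K_n\times S_n=-J_n$ we get
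\[
(\hat J_n+\zeta\hat K_n)(1+i\zeta\hat S_n)=(1+\zeta^2)\hat J_n+2\zeta\hat S_n+2i\zeta^2 .
\]
In the same way $(1+i\zeta\hat S_n)(\hat J_{n-1}+\zeta\hat K_{n-1})$ equals the right side with $J_{n-1}$ in place of $J_n$. Subtracting gives the claim.

For $x\ge k$ let $T(x,k)=L_x\cdots L_{k+1}$ and $T(k,x)=T(x,k)^{-1}$. We write $T_t$ for the same matrices at time $t$. Let $V_x(t)$ solve $\dot V_x=M_xV_x$, $V_x(0)=I$. These matrices are entire in $z$, have determinant one, and are unitary for real $z$. The zero curvature equation gives
\begin{equation}\label{flat}
T_t(x,k)V_k(t)=V_x(t)T(x,k).
\end{equation}
For $|z|\le1$ the Hermitian part of $M_x$ has norm at most $C|y||K_x|$. This and an expansion at $z=0$ give
\begin{equation}\label{Vbasic}
\log\|V_x(t)\|\le C|y|\int_0^t|K_x(s)|\,ds,\qquad V_0(t)=I-\tfrac{iz}2\hat Q_t+O(z^2).
\end{equation}

The reflection $S_n\mapsto S_{1-n}$ preserves the class of equilibrium solutions. It replaces $T(x,k;z)$ by $T(-x,-k;-z)$ and $V_0(t;z)$ by $V_0(t;-z)$. Also, $B\mapsto\sigma_2\overline B\sigma_2$ preserves norms and replaces $z$ by $\bar z$ in all of these matrices. So each statement below has a \emph{mirror image}, with left and right exchanged and with $-\bar z$ in place of $z$.

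\section{The spherical carousel}

The matrices $T$ are the transfer matrices of the Dirac operator $\psi\mapsto-2i\hat S_{\lceil x\rceil}\psi'(x)$. For real $z$, step $n$ of its eigenvalue equation rotates the point $\nn(\psi)$ about the axis $S_n$ by an angle $|z|$. For $y>0$ the point is also pushed towards $-S_n$. We call this evolution the spherical carousel.

\subsection{Growth rates}

Define
\begin{equation}\label{gammaeta}
\gamma(z)=\frac12\Big(y\coth\nu y-\frac1\nu\Big),\qquad
\eta(z)=\sin a\,\sinh y\;\frac{\nu\coth\nu y-\coth y}{\nu-1},
\end{equation}
where the case $\nu=1$ is understood as a limit. Let $\omega=\eta/\gamma$; this will be the velocity of the eigenvalue $z$. For $|z|\le1$ we have
\begin{equation}\label{sizes}
cy^2\le\gamma\le Cy^2,\qquad c\le\Delta\gamma\le C,\qquad \omega=\big(2+\tfrac2\nu\big)a\,\big(1+O(|z|^2)\big).
\end{equation}
With $P=2\nu^2/\sinh^2\nu y$, the function $k=\nu\coth\nu y$ satisfies $k'=-P/2$ and $k''=Pk$. It follows that
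\begin{equation}\label{key}
\Delta\gamma=\frac{2\nu^2}{\sinh^2\nu y}\,\gamma,\qquad
\Delta\eta=\frac{2\nu^2}{\sinh^2\nu y}\,\eta=\omega\,\Delta\gamma .
\end{equation}
For the soliton thermodynamics of this model by Bethe ansatz methods, see Bastianello, Krajnik and Ilievski (2024).

\begin{proposition}\label{prop:growth}
Let $|z|\le1$ and let $p$ be an $\cF_k$-measurable unit vector. Put $\psi_n=T(n,k)p$. For all $\ell\ge1$ and $u>0$, each of the two variables
\[
\log\|\psi_{k+\ell}\|-\ell\gamma,\qquad
\sum_{n=k+1}^{k+\ell}\big(\sin a\,\sinh y\;S_n\cdot\nn(\psi_n)+\eta\big)
\]
exceeds $u|y|\sqrt\ell$ in absolute value with probability at most $Ce^{-cu^2}$.
\end{proposition}

\begin{proof}
Let $U_n=S_n\cdot\nn(\psi_{n-1})$ and $\chi(U)=\cosh y-U\sinh y$. Since $L_n^*L_n=e^{-y\hat S_n}$,
\begin{equation}\label{step}
\|\psi_n\|^2=\chi(U_n)\|\psi_{n-1}\|^2,\qquad S_n\cdot\nn(\psi_n)=-\partial_y\log\chi(U_n).
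\end{equation}
By isotropy, the law of $U_{n+1}$ given $\cF_n$ depends only on $S_n\cdot\nn(\psi_n)$. So $(U_n)$ is a Markov chain, and it inherits property (C).

We compute its kernel from $U$ to $U'$. Write $u_\pm=(1\pm U)/2$, and define $u'_\pm$ in the same way. In an orthonormal basis whose first vector is parallel to $\psi_n$, the coordinates of $e_n$ have squared moduli $e^{\mp y}u_\pm/\chi(U)$, and those of $e_{n+1}$ have squared moduli $u'_\pm$. Also $(1+S_n\cdot S_{n+1})/2=|e_n^*e_{n+1}|^2$. So the transition density with respect to $dU'/2$ is
\[
\frac{\nu}{\chi(U)^{\nu-1}}\int_0^{2\pi}
\Big|\sqrt{e^{-y}u_+u'_+}+e^{i\varphi}\sqrt{e^{y}u_-u'_-}\,\Big|^{2\nu-2}\frac{d\varphi}{2\pi}.
\]
The integral is symmetric in $U,U'$. Hence the stationary law is
\[
\pi(dU)=\frac{\chi(U)^{\nu-1}}{Z}\,\frac{dU}2,\qquad Z=\frac{\sinh\nu y}{\nu\sinh y}.
\]
The $\pi$-mean of $\frac12\log\chi$ is $\frac12\partial_\nu\log Z=\gamma$. The $\pi$-mean of $\partial_y\log\chi$ is $(\nu-1)^{-1}\partial_y\log Z$, which is the fraction in the definition of $\eta$.

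Thus both variables have the form $\sum\phi(U_n)$ with $\int\phi\,d\pi=0$ and $|\phi|\le C|y|$. Let $\mathcal P$ be the transition operator. By (C), $f=\sum_{i\ge0}\mathcal P^i\phi$ is bounded by $C|y|$, and $\phi=f-\mathcal Pf$. So up to an error $C|y|$, the sum is a martingale with increments bounded by $C|y|$. Azuma's inequality completes the proof.
\end{proof}

The last step, applied to the chain $(S_n)$, also shows that $\ell^{-1/2}(S_1+\dots+S_\ell)$ has Gaussian tails, uniformly in $\ell$. Since $\gamma\ge cy^2$, the proposition implies
\begin{equation}\label{lowtail}
\PP\big(\log\|T(k+\ell,k)p\|<\ell\gamma/2-u\big)\le Ce^{-c(\ell y^2+u)},\qquad u\ge0 .
\end{equation}

\subsection{Weyl directions}

From now on $|z|\le1$ and $y>0$. If $p,q$ are unit vectors and $\det T=1$, then $\dist(Tp,Tq)\le(\|Tp\|\|Tq\|)^{-1}$. By \eqref{lowtail}, the direction of $T(x,k)e_k$ therefore converges a.s.\ as $k\to-\infty$. Let $v_x$ be a unit vector with the limiting direction. For every $\cF_k$-measurable $p\neq0$,
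\begin{equation}\label{forget}
\E\dist\big(T(x,k)p,\,v_x\big)\le Ce^{-c(x-k)y^2},\qquad x\ge k .
\end{equation}
The direction of $v_x$ is a rotation equivariant function of $S_n$, $n\le x$, and $T(x,k)v_k$ is parallel to $v_x$. The mirror construction gives $w_x$, a function of $S_n$, $n>x$. Put
\[
H(x)=\log\|T(x,0)v_0\|,\qquad \tilde H(x)=\log\|T(x,0)w_0\|,\qquad
\alpha_x=-\log\dist(v_x,w_x).
\]
These are jointly measurable in $z$ and the spins. By \eqref{transv}, $\alpha_x\ge0$ has an exponential tail. By Proposition \ref{prop:growth} and stationarity, $H(x)-x\gamma$ has mean zero and Gaussian tails on the scale $y\sqrt{|x|}$, for both signs of $x$. We write $v_x(t)$, $w_x(t)$, $\alpha_x(t)$ and $H_t$ for the same functions of the spins at time $t$.

\begin{lemma}\label{lem:weyl}
For fixed $z,x,t$, almost surely $V_x(t)v_x\parallel v_x(t)$ and $V_x(t)w_x\parallel w_x(t)$.
\end{lemma}

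\begin{proof}
Let $k\to-\infty$. Then $T(k,x)v_x\to0$ and $T_t(k,x)v_x(t)\to0$ in probability. By \eqref{Vbasic} and (D), the matrices $V_k(t)$ are tight. So by \eqref{flat}, $T_t(k,x)V_x(t)v_x\to0$ in probability as well. Since $\det T_t(k,x)=1$, we get $\det(V_x(t)v_x,v_x(t))=0$. The second claim is the mirror image.
\end{proof}

Fix $t\ge1$, write $V=V_0(t)$, and define the \emph{height functions}
\[
F(z)=\log\|Vw_0\|+\alpha_0,\qquad \tilde F(z)=\log\|Vv_0\|+\alpha_0 .
\]
They are mirror images of each other. Determinants are preserved, so Lemma \ref{lem:weyl} gives
\begin{equation}\label{sums}
F+\tilde F=\alpha_0+\alpha_0(t),\qquad H(x)+\tilde H(x)=\alpha_x-\alpha_0 .
\end{equation}
For any $p\in\CC^2$,
\[
VT(0,x)p=\frac{\det(p,T(x,0)w_0)\,Vv_0-\det(p,T(x,0)v_0)\,Vw_0}{\det(v_0,w_0)} .
\]
Thus $VT(0,x)$ is a sum of two rank one matrices, with norms $e^{\tilde F+\tilde H(x)}$ and $e^{F+H(x)}$. By \eqref{sums},
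\begin{equation}\label{rankone}
\Big|\,\|VT(0,x)\|-e^{F+H(x)}\Big|\le e^{\alpha_x+\alpha_0(t)-F-H(x)} .
\end{equation}

\section{First estimates for the height function}

\subsection{Conventions and blocks}\label{s:blocks}

Let $N\ge t$ be a large parameter. A random variable $X$ is \emph{negligible} if $\E|X|=O(N^{-k})$ for every $k$. We write $X\prec Y$ if $(|X|-(\log N)^CY)_+$ is negligible for some $C$. Such statements are always uniform in $t$, $z$ and the other parameters. For example,
\[
\alpha_x\prec1,\qquad H(x)-x\gamma\prec y\sqrt{|x|}\quad\text{for }|x|\le N^5 .
\]
We work in the regions
\[
\Omega=\{|z|\le1,\ y\ge\tfrac12N^{-2}\},\qquad \Omega'=\{|z|\le\tfrac12,\ y\ge N^{-2}\}.
\]
Let $\eps=N^{-A}$, where the constant $A\ge10$ is chosen in Lemma \ref{lem:reg}. Fix a smooth radial probability density supported in the unit disk, and let $X^\eps$ be the convolution of $X(z)$ with its rescaling to radius $\eps$. If $X(z)$ is negligible on $\Omega$, then so is $\int_\Omega|X|$, and hence so is $\sup_{\Omega'}(|X^\eps|+|\Delta X^\eps|)$.

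Given $z_0\in\Omega$ with imaginary part $y_0$, let $D$ and $2D$ be the open disks about $z_0$ of radii $y_0/4$ and $y_0/2$. Put
\[
b=\lceil y_0^{-2}\log^2N\rceil .
\]
For $z\in2D\cap\Omega$, the right side of \eqref{forget} is negligible once $x-k\ge b$. For $j\in\Z$ and $k=(j-2)b$ define
\[
Y_j(z)=\log\|T(k+2b,k)e_k\|-\log\|T(k+b,k)e_k\| .
\]
These functions have the following properties on $2D\cap\Omega$.
\begin{enumerate}[(i)]
\item $Y_j$ is a difference of two subharmonic functions. Each of them is at most $b$ in absolute value, and is $\prec1$ by Proposition \ref{prop:growth}.
\item The $Y_j$ with $j$ in a given residue class modulo $3$ are independent, by (B).
\item $Y_j-\big(H(jb)-H((j-1)b)\big)$ is negligible, and hence so is $\E Y_j-b\gamma$.
\end{enumerate}
For (iii), write both quantities as sums of $b$ terms $\frac12\log\chi(U_n)$, as in \eqref{step}. Each term is a Lipschitz function of the direction of the solution, so \eqref{forget} applies.

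When $2D\subset\Omega$, call a random function $X$ on $2D$ \emph{tame} if, up to a negligible error, it is a sum of a bounded number of terms $\pm u$ with $u$ subharmonic and $u(z)\prec1$. For such $X$,
\begin{equation}\label{tame}
\int_D|\Delta X^\eps|\prec1 .
\end{equation}
Indeed, integration by parts against a smooth cutoff gives $\int_D\Delta u^\eps\le Cy_0^{-2}\int_{2D}|u|$.

\begin{lemma}\label{lem:reg}
If $A$ is large enough, then $H(x;z)-H(x;z')\prec1$ for $0\le x\le N^4$ and all $z,z'\in\Omega$ with $|z-z'|\le2\eps$.
\end{lemma}

\begin{proof}
Use the blocks for $z_0=z$. Fix $j$, let $k=(j-2)b$, and let $\psi_n,\psi'_n$ be the vectors $T(n,k)e_k$ at $z$ and $z'$. Then
\[
|\det(\psi_n,\psi'_n)-\det(\psi_{n-1},\psi'_{n-1})|\le C\eps\|\psi_{n-1}\|\|\psi'_{n-1}\| .
\]
By \eqref{lowtail}, with probability at least $1-N^{-6}$ we have $\|\psi_m\|\le N^C\|\psi_n\|$ for all $k\le m\le n\le k+2b$, and the same for $\psi'$. On this event $\dist(\psi_n,\psi'_n)\le\eps N^{C}$, so $|Y_j(z)-Y_j(z')|\le\eps N^C$. Here $C$ does not depend on $A$, and we choose $A$ so that $\eps N^C\le N^{-4}$.

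Call $j$ exceptional if $|Y_j(z)-Y_j(z')|>N^{-4}$. By (ii), a residue class contains $m$ or more exceptional $j\in[1,N^4]$ with probability at most $N^{-2m}$. We take $m=\lceil\log N\rceil$. Each exceptional block contributes $\prec1$, as does the last incomplete block. The claim now follows from (iii).
\end{proof}

\subsection{Averaging the current}

For $B\in\{N^{1/3},N\}$ let $\ell_B=\lfloor B^4\rfloor$ and
\[
Z_B=\frac1{\ell_B}\sum_{|x|<\ell_B}\int_0^t|K_x(s)|\,\ind(|K_x(s)|>B)\,ds .
\]
Let $\cG$ be the event that $Z_B\le17N/B$ for both values of $B$. It is its own mirror image. By (D), $\E Z_B\le16t/B$. Independent centered variables satisfy $\E|\sum X_i|^{3/2}\le2\sum\E|X_i|^{3/2}$ (von Bahr and Esseen, 1965). Applying this at each time $s$ gives $\|Z_B-\E Z_B\|_{3/2}\le Ct\ell_B^{-1/3}$. Therefore
\begin{equation}\label{G}
\PP(\cG^c)\le C(t/N)^{3/2}N^{-1/6}.
\end{equation}
On $\cG$ we have $\int_0^t|K_0|\,ds\le18N^2$, so by \eqref{Vbasic}
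\begin{equation}\label{crude}
\log\|V\|\le CN^2y\qquad\text{on }\cG .
\end{equation}
We say that a statement holds \emph{typically} if the probability that $\cG$ occurs and the statement fails is negligible. Polynomially many such statements typically hold together.

\begin{lemma}\label{lem:apriori}
For $z,z'\in\Omega$ with $|z-z'|\le2\eps$,
\[
\ind_\cG\,(F(z)-t\eta(z))\prec1+yN^{2/3},\qquad \ind_\cG\,(F(z)-F(z'))\prec1 .
\]
\end{lemma}

\begin{proof}
Let $f_x=\log\|V_x(t)v_x\|$. By Lemma \ref{lem:weyl} and Fubini's theorem, $f_x=\int_0^tj_x(s)\,ds$ a.s., where
\[
j_x=\Re(v_x^*M_xv_x)=\tfrac12\sinh y\,(\cos a\,J_x+\sin a\,K_x)\cdot\nn(v_x).
\]
By \eqref{flat} and Lemma \ref{lem:weyl}, $f_0+H_t(x)=f_x+H(x)$. By \eqref{sums}, $F=\alpha_0(t)-f_0$. Averaging over $0\le x<\ell=\ell_B$ gives
\begin{equation}\label{avg}
F-t\eta=\alpha_0(t)+\frac1\ell\sum_x\big(H_t(x)-H(x)\big)-\int_0^t\frac1\ell\sum_x\big(j_x(s)+\eta\big)\,ds .
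\end{equation}
Let $j_x^B=j_x\ind(|K_x|\le B)$. It is $\cF_{x+1}$-measurable and bounded by $CyB$. By (D),
\[
\E[j_x^B|\cF_x]=\sin a\,\sinh y\;S_x\cdot\nn(v_x)+O(y/B).
\]
Azuma's inequality and Proposition \ref{prop:growth} give
\[
\frac1\ell\sum_x(j_x^B+\eta)\prec\frac{yB}{\sqrt\ell}+\frac yB\le\frac{Cy}B .
\]
The same holds at each time $s$. The terms $j_x-j_x^B$ contribute at most $CyZ_B$ to the integral in \eqref{avg}. So on $\cG$ this integral is $\prec yN/B$.

For $B=N^{1/3}$ we have $H_t(x)-H(x)\prec yN^{2/3}$, which proves the first claim. For $B=N$ the integral is $\prec1$. The second claim then follows from Lemma \ref{lem:reg}, applied at times $0$ and $t$.
\end{proof}

We will use the second estimate in the following form. By Jensen's inequality, for every $z\in\Omega'$ and $m>0$,
\begin{equation}\label{jensen}
\int_{|z'-z|\le\eps}\big(|F(z')-F^\eps(z)|-m\big)_+\,dz'
\le\frac C{\eps^2}\iint\big(|F(z')-F(z'')|-m\big)_+\,dz'dz'' .
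\end{equation}
Here $dz'$ is area measure, and the double integral is over $z',z''\in\Omega$ with $|z'-z''|\le2\eps$. The right side does not depend on $z$. It is negligible on $\cG$ when $m$ is a large enough power of $\log N$.

\section{Oscillation theory in the complex plane}

In the hyperbolic carousel, the increase of the phase function in the spectral parameter counts eigenvalues. Here they are counted by the Laplacian of $H$. The next lemma compares this count with the Laplacian of $F$.

\begin{lemma}\label{lem:sub}
There is a $C_1$ so that typically the following holds for all $z\in\Omega'$ and $|x|\le N^3$:
\[
\text{if}\quad F^\eps(z)+x\gamma(z)\ge(\log N)^{C_1}(1+y\sqrt{|x|}),\quad\text{then}\quad
\Delta\big(F+H(x)\big)^\eps(z)\ge-1 .
\]
\end{lemma}

\begin{proof}
Fix $x$, and put $m=(\log N)^{C_1}$ with $C_1\ge2$ large. The set of $z'\in\Omega$ at which
\[
\alpha_x+\alpha_0(t)>m/2\qquad\text{or}\qquad|H(x)-x\gamma|>\tfrac m8\big(1+\sqrt{|x|}\,\Im z'\big)
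\]
has negligible area. By \eqref{jensen}, on $\cG$ so does the set where $|z'-z|\le\eps$ and $F(z')<F^\eps(z)-m/4$. The bound on this area is the same random variable for all $z$.

Suppose that $z$ satisfies the hypothesis. At all other points $z'$ within $\eps$ of $z$ we have $F+H(x)\ge m/2$ and $\alpha_x+\alpha_0(t)\le m/2$. Let $u=\log\|VT(0,x)\|$. By \eqref{rankone}, at almost all of these points
\[
|u-F-H(x)|\le2e^{-m/2}.
\]
On the two exceptional sets, \eqref{crude} bounds the same difference by $CN^3+\alpha_0$. So on $\cG$ its integral over $|z'-z|\le\eps$ is bounded by a negligible variable that does not depend on $z$. Hence typically $|\Delta(u-F-H(x))^\eps(z)|\le1$ for all such $z$. Finally, $\Delta u^\eps\ge0$ because $VT(0,x)$ is entire.
\end{proof}

We now let $x$ depend on $z$. This gives a differential inequality for the fluctuation
\[
\Phi=F^\eps-t\eta .
\]

\begin{proposition}\label{prop:local}
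There is a $C_2$ with the following property. Let $|z_0|\le\frac14$, $y_0\ge\frac12N^{-2/3}$ and $0\le\lambda\le N^{5/2}$, and put
\[
m=(\log N)^{C_2}\big(1+y_0\sqrt{N|z_0|+\lambda}\,\big).
\]
Typically there is a continuous function $\xi$ on $D$ with $|\xi|\le m$ so that, in the sense of distributions,
\[
\Delta(\Phi+\xi)\ge\lambda\Delta\gamma-my_0^{-2}\qquad\text{on the open set }\{z\in D:\Phi>\lambda\gamma+m\}.
\]
\end{proposition}

\begin{proof}
For $z\in D$ let $x(z)=-b\lfloor(t\omega(z)+\lambda)/b\rfloor$. This function is deterministic, and $|x(z)|\le C(N|z_0|+\lambda+b)\le N^3$. We have
\[
F^\eps(z)+x(z)\gamma(z)\ge\Phi(z)-\lambda\gamma(z).
\]
So if $C_2$ is large, Lemma \ref{lem:sub} applies with $x=x(z)$ at every point $z$ of the set in the statement. Define
\[
\rho(z)=\sum_{j=1}^{x(z)/b}\Delta(Y_j-\E Y_j)^\eps(z),
\]
where $\sum_{j=1}^k$ means $-\sum_{j=k+1}^0$ for $k<0$. By (iii), typically
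\[
\Delta H(x)^\eps(z)\big|_{x=x(z)}=x(z)\Delta\gamma(z)+\rho(z)+O(1)\qquad\text{for all }z\in D .
\]
Lemma \ref{lem:sub} and the identity \eqref{key} now give
\[
\Delta\Phi+\rho\ge-x(z)\Delta\gamma-t\Delta\eta-C\ge\lambda\Delta\gamma-Cb
\]
on the set in the statement. Note that $Cb\le my_0^{-2}$. We take
\[
\xi(z)=\frac1{2\pi}\int_D\log\frac{|z-z'|}{y_0}\,\rho(z')\,dz',
\]
so that $\Delta\xi=\rho$ on $D$. It remains to bound $\xi$.

For fixed $z$ we have $\xi(z)=\sum_j\Xi_j$, where
\[
\Xi_j=\pm\frac1{2\pi}\int_{D_j}\log\frac{|z-z'|}{y_0}\,\Delta(Y_j-\E Y_j)^\eps(z')\,dz'
\]
for deterministic sets $D_j\subset D$. At most $n=C(1+y_0^2(N|z_0|+\lambda))$ of these sets are nonempty. The $\Xi_j$ are centered, and they are independent within each residue class modulo $3$. The function $\Delta(Y_j-\E Y_j)^\eps$ is bounded by $N^C$, and its $L^1(D)$ norm is $\prec1$ by \eqref{tame}. Splitting the integral at $|z-z'|=N^{-C}$ shows that $\Xi_j\prec1$. Truncation and Hoeffding's inequality give $\xi(z)\prec\sqrt n$. As $\xi$ is $N^C$-Lipschitz, a union bound over a grid gives $\sup_D|\xi|\prec\sqrt n$.
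\end{proof}

\section{The upper bound}\label{s:upper}

\subsection{A maximum principle}

\begin{theorem}\label{thm:height}
There is a $C$ so that typically, for all $z\in\Omega'$,
\[
|F^\eps-t\eta|+|\tilde F^\eps+t\eta|\le(\log N)^C\big(1+N^{2/3}|z|^2\big).
\]
\end{theorem}

\begin{proof}
It suffices to bound $\Phi=F^\eps-t\eta$ from above. The mirror image then bounds $\tilde F^\eps+t\eta$ from above, and the sum of the two is nonnegative by \eqref{sums}.

Let $\delta=1/\log N$ and define the barrier
\[
g=N^{2/3}g_0^{1-\delta},\qquad g_0=y^2+\delta a^2+N^{-2/3}.
\]
On $\Omega'$ we have $1\le g_0^{-\delta}\le e$, so
\[
\delta(1+N^{2/3}|z|^2)\le g\le e(1+N^{2/3}|z|^2).
\]
Also $|\nabla\log g|\le2/y$. With $s=y^2/g_0\in(0,1]$, a direct computation gives
\begin{equation}\label{barrier}
y^2\Delta g/g\le(1-\delta)\big((2+2\delta)s-4\delta s^2\big)\le2(1-\delta)^2 .
\end{equation}

Let $\Lambda$ be the maximum of $\Phi/g$ over $\Omega'$, attained at $z_*=a_*+iy_*$. Suppose that $\Lambda>(\log N)^{C_3}$, where $C_3$ is a large constant. By Lemma \ref{lem:apriori}, typically $|\Phi|\le(\log N)^C(1+yN^{2/3})$ on $\Omega'$. For large $C_3$ this forces $y_*\ge N^{-2/3}$ and $|z_*|\le\delta$. It also shows that $h=\Phi(z_*)=\Lambda g(z_*)$ is at most $N$.

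Typically the conclusion of Proposition \ref{prop:local} holds for all admissible $z_0\in N^{-1}(\Z+i\Z)$ and all admissible integers $\lambda$ at once. We apply it with $|z_0-z_*|\le1/N$ and
\[
\lambda=\big\lfloor(1-\delta/2)\,h/\gamma(z_*)\big\rfloor\le N^{5/2}.
\]
We have $h\ge(\log N)^{C_3-1}(1+N^{2/3}|z_*|^2)$, and in particular $N|z_*|^3\le h^{3/2}$. Also $y_0^2\lambda\le Ch$. So for large $C_3$,
\[
1\le m\le C(\log N)^{C_2}h^{3/4}\le\delta^4h .
\]

Let $D_*\subset D$ be the closed disk of radius $\delta y_*/100$ about $z_*$. On $D_*$, each of $g$, $\gamma$ and $y^{-2}$ is within a factor $1\pm\delta/20$ of its value at $z_*$. Consider
\[
G=\Phi+\xi-\Lambda g-\frac{\delta h}{8y_*^2}|z-z_*|^2 .
\]
We have $G(z_*)\ge-m$, while $G\le m-c\delta^3h<-m$ on $\partial D_*$. So $G$ attains its maximum over $D_*$ at an interior point $z_1$. At this point
\[
\Phi\ge\Lambda g-2m\ge(1-\delta/20)h-2m>\lambda\gamma+m .
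\]
Hence the inequality of Proposition \ref{prop:local} holds near $z_1$. By \eqref{key}, $y^2\Delta\gamma\ge(2-C\delta^2)\gamma$ on $D_*$. Together with \eqref{barrier} this gives, near $z_1$,
\[
y_*^2\Delta G\ge2h\Big(1-\frac\delta2-\frac\delta{10}\Big)-2h\Big(1-2\delta+\frac\delta{10}\Big)-\frac{\delta h}2-C\delta^2h>\delta h .
\]
A continuous function whose Laplacian is bounded below by a positive constant has no local maximum. This contradiction shows that $\Lambda\le(\log N)^{C_3}$.
\end{proof}

\subsection{From the height function to the current}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:1}]
The function $u=\log\|V\|$ is continuous and subharmonic, and it vanishes on $\R$. By \eqref{rankone} with $x=0$,
\[
u\le\log2+|F|+\alpha_0+\alpha_0(t)\qquad\text{a.e.}
\]
Since $u\le u^\eps$, \eqref{jensen} shows that typically $u\le|F^\eps|+(\log N)^C$ on $\Omega'$. For $|z|\le N^{-1/3}$ we have $t|\eta|\le C$ by \eqref{sizes}. We use Theorem \ref{thm:height} for $y\ge N^{-2}$ and \eqref{crude} for smaller $y$. They show that typically
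\[
u\le(\log N)^C\qquad\text{on the half-disk }\{|z|\le N^{-1/3},\ y\ge0\}.
\]
Seen from $iy$, the semicircle has harmonic measure at most $CyN^{1/3}$. So $u(iy)\le CyN^{1/3}(\log N)^C$. On the other hand $u(iy)=y|Q_t|/2+O(y^2)$ as $y\downarrow0$, by \eqref{Vbasic}. With \eqref{G} we conclude that for all large $t$ and all $N\ge t$,
\[
\PP\big(|Q_t|>N^{1/3}(\log N)^C\big)\le C(t/N)^{3/2}N^{-1/6}.
\]
Summing over $N=2^kt$, $k\ge0$, gives $\E|Q_t|^2\le t^{2/3}(\log t)^C$.
\end{proof}

\section{The lower bound}\label{s:lower}

In this section $N=t$. Let $C_4$ be a large constant, let $t$ be large depending on $C_4$, and set
\[
R=(\log t)^{C_4},\qquad r=Rt^{-1/3},\qquad z_0=r(1+i),\qquad \ell=\lfloor r^{-2}R^{-100}\rfloor .
\]
We use the disks $D,2D$ and the length $b$ attached to $z_0$ in Section \ref{s:blocks}. The earlier estimates are uniform in $z_0$, so their constants do not depend on $C_4$. Let $x_1=\lceil tr\rceil$, and let $x_2$ be the least multiple of $\ell$ exceeding $6tr$. Both $x_1r^2$ and $x_2r^2$ have order $R^3$.

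\subsection{The eigenvalues move}

For $k<l$ consider the entire function
\[
d_{k,l}(z)=\det\big(T(l,k)e_k,\,e_{l+1}\big).
\]
Its zeros are the eigenvalues of the Dirac operator on $[k,l]$ with boundary conditions $e_k$ and $e_{l+1}$. Put $d_1=d_{-x_1,-b}$ and $d_2=d_{0,x_2}$, and let $d_2'$ be $d_{0,x_2}$ at time $t$. By (B), the functions $|d_1|$ and $|d_2|$ are independent. By Proposition \ref{prop:growth} and \eqref{transv},
\begin{equation}\label{logd}
\E\big[(\log|d(z)|)^2\big]\le CR^6\qquad\text{for }d\in\{d_1,d_2,d_2'\},\ z\in2D .
\end{equation}

\begin{lemma}\label{lem:tame}
The function $\alpha_x$ is tame. If $2b\le l-k\le t$, then so are
\[
\log|d_{k,l}|-\log\|T(l,k)v_k\|\qquad\text{and}\qquad\log|d_{k,l}|-\log\|T(k,l)w_l\| .
\]
\end{lemma}

\begin{proof}
Let $p=T(x,x-b)e_{x-b}$ and $q=T(x,x+b)e_{x+b+1}$. Then
\[
\log\dist(p,q)=\log|\det(p,q)|-\log\|p\|-\log\|q\|
\]
is tame, by Proposition \ref{prop:growth} and \eqref{transv}. By \eqref{forget}, $\dist(p,q)-\dist(v_x,w_x)$ is negligible. The same is true for the logarithms. This follows from the inequality $|\log(u/u')|^2\le C|u-u'|/\min(u,u')$, the Cauchy--Schwarz inequality and \eqref{transv}. So $\alpha_x$ is tame.

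The same argument shows that
\[
\log|d_{k,l}|-\log\|T(l,k)e_k\|=\log\dist(T(l,k)e_k,e_{l+1})
\]
is tame. Next compare $\log\|T(l,k)e_k\|$ with $\log\|T(l,k)v_k\|$, step by step. By \eqref{forget}, the contributions after the first $b$ steps differ negligibly. The first $b$ steps contribute tame functions, by (i) and (iii). The last claim is the mirror image.
\end{proof}

\begin{proposition}\label{prop:move}
If $C_4$ is large enough, then $\sup_{z\in D}\E\big|\log|d_2'(z)/d_2(z)|\big|\ge c/R$.
\end{proposition}

\begin{proof}
By \eqref{sizes}, $1.4r\le\omega\le5.1r$ on $D$. Hence $t\eta-x_1\gamma$ and $x_2\gamma-t\eta$ are at least $cR^3$ there. For large $C_4$ this dominates the error $C(\log t)^CR^2$ in Theorem \ref{thm:height}, as well as the threshold $C(\log t)^{C_1}R^{3/2}$ in Lemma \ref{lem:sub}.

We apply that lemma with $x=-x_1$. We also apply its mirror image to the chain shifted by $x_2$, whose height function is $\tilde F_{x_2}=\log\|V_{x_2}(t)v_{x_2}\|+\alpha_{x_2}$. Outside an event $\mathcal B$ of probability at most $Ct^{-1/6}$, we get on $D$
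\[
\Delta\big(F-\log\|T(0,-x_1)v_{-x_1}\|\big)^\eps\ge-1,\qquad
\Delta\big(\tilde F_{x_2}+\log\|T(0,x_2)w_{x_2}\|\big)^\eps\ge-1 .
\]
By \eqref{flat}, Lemma \ref{lem:weyl} and \eqref{sums},
\[
F+\tilde F_{x_2}+\log\|T(0,x_2)w_{x_2}\|=\log\|T_t(0,x_2)w_{x_2}(t)\|+\alpha_0+\alpha_{x_2}(t).
\]
Add the two inequalities, and use Lemma \ref{lem:tame} at times $0$ and $t$ together with the tameness of $Y_0$. This gives a tame function $X$ so that
\begin{equation}\label{moved}
\Delta(\log|d_1|)^\eps\le\Delta(\log|d_2'|)^\eps+|\Delta X^\eps|+2\qquad\text{on }D,\text{ outside }\mathcal B .
\end{equation}
Informally, most eigenvalues in $D$ of the left interval at time $0$ are found in the right interval at time $t$.

Let $\varrho=r/R^2$. Write $f^\star$ for $f^\eps$ mollified once more at radius $\varrho$. Let $D'$ be the disk of radius $r/8$ about $z_0$, and let $\cU$ be the set of points of $D'$ at distance more than $2\varrho$ from all zeros of $d_2$. Then $\Delta(\log|d_2|)^\star=0$ on $\cU$. The number of zeros of $d_2$ in $D$ is at most $Cr^{-2}\int_{2D}|\log|d_2||$, which has mean at most $CR^3$. So $D'\setminus\cU$ has expected area at most $Cr^2/R$, and $\cU$ has expected area at least $cr^2$.

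The set $\cU$ is independent of $|d_1|$. By Lemma \ref{lem:tame}, $\E\log|d_1|=x_1\gamma+\E X_1$ with $X_1$ tame. By \eqref{sizes} and \eqref{tame},
\[
\E\int_\cU\Delta(\log|d_1|)^\star\ge cx_1r^2-(\log t)^C\ge cR^3 .
\]
The integral has $L^2$ norm at most $CR^3$ by \eqref{logd}, so the event $\mathcal B$ contributes $o(1)$ to its mean. Outside $\mathcal B$, mollifying \eqref{moved} bounds the integral by
\[
\int_\cU\Delta(\log|d_2'/d_2|)^\star+\int_D(|\Delta X^\eps|+2)
\le\frac C{\varrho^2}\int_D\big|\log|d_2'/d_2|\big|+\int_D(|\Delta X^\eps|+2).
\]
Taking expectations gives $cR^3\le CR^4\sup_D\E\big|\log|d_2'/d_2|\big|+(\log t)^C$, and the claim follows.
\end{proof}

\subsection{The spin profile determines the spectrum}

The next estimate is of Wong--Zakai type. It says that the transfer matrix is nearly determined by the total spins of blocks of length $\ell$. Put $s=r\sqrt\ell$, which has order $R^{-50}$.

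\begin{lemma}\label{lem:coarse}
For $|z|\le2r$ and integers $1\le q\le s^{-2}$,
\[
\E\|T_t(q\ell,0)-T(q\ell,0)\|\le C\Big(s+s^{-2}r\sqrt{W(\ell,t)}\Big).
\]
\end{lemma}

\begin{proof}
Let $B_k=T(k\ell,(k-1)\ell)$. Let $\Sigma_k$ be the sum of the spins in this block, and put $\tilde B_k=\exp(\frac{iz}2\hat\Sigma_k)$. On the circle $|z|=\ell^{-1/2}$ both matrices have bounded moments of all orders, by Proposition \ref{prop:growth} and the remark after it. By Cauchy's formula, their $j$th Taylor coefficients at $z=0$ have $L^p$ norm at most $C_p\ell^{j/2}$.

The two matrices have the same linear coefficient, and it has mean zero. Since both have determinant one, their quadratic coefficients have the same trace. By rotation invariance the mean of each coefficient is a scalar matrix, so the quadratic coefficients have the same mean. Thus for $|z|\le2r$ and $B\in\{B_k,\tilde B_k\}$,
\begin{equation}\label{moments}
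\begin{aligned}
\|B-I\|_{L^p}&\le C_ps, &\qquad \|\E B-I\|&\le Cs^2,\\
\|B_k-\tilde B_k\|_{L^p}&\le C_ps^2, & \|\E(B_k-\tilde B_k)\|&\le Cs^3 .
\end{aligned}
\end{equation}
These bounds also hold conditionally on $\cF_{(k-1)\ell}$. For the $L^p$ norms this follows from (A). For the means, delete the first $\lceil\log^2t\rceil$ spins of the block. This changes both matrices by $O(r\log^2t)=O(s^3)$ in conditional $L^1$. By (C) and (A), conditioning changes the means of the shortened matrices only negligibly.

Let $P_k=B_k\cdots B_1$ and $\tilde P_k=\tilde B_k\cdots\tilde B_1$. By Taylor expansion and the first line of \eqref{moments}, $\E[\|\tilde B_kp\|^8|\cF_{(k-1)\ell}]\le(1+Cs^2)\|p\|^8$ for every vector $p$. So products of at most $s^{-2}$ consecutive $\tilde B_k$ are bounded in $L^8$. Let $a_k$ be the mean squared Hilbert--Schmidt norm of
\[
P_k-\tilde P_k=B_k(P_{k-1}-\tilde P_{k-1})+(B_k-\tilde B_k)\tilde P_{k-1}.
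\]
The conditional means of $B_k^*B_k-I$ and $B_k^*(B_k-\tilde B_k)$ are $O(s^2)$ and $O(s^3)$. Hence
\[
a_k\le(1+Cs^2)a_{k-1}+Cs^3\sqrt{a_{k-1}}+Cs^4\le(1+Cs^2)a_{k-1}+Cs^4 ,
\]
and so $a_q\le Cs^2$. The same holds at time $t$.

It remains to compare $\tilde P_q$ at times $0$ and $t$. We have
\[
\|\tilde B_k(t)-\tilde B_k\|\le r|\Sigma_k(t)-\Sigma_k|\,e^{r|\Sigma_k(t)|+r|\Sigma_k|},
\]
which has $L^{4/3}$ norm at most $Cr\sqrt{W(\ell,t)}$. Replace the $q$ factors one at a time, and use H\"older's inequality with exponents $8,\frac43,8$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:2}]
Suppose that $r^2W(\ell,t)\le R^{-300}$. Cut $(0,x_2]$ into $n\le CR^3$ intervals, each made of at most $s^{-2}$ blocks of length $\ell$. Fix $z\in D$, and let $A_i$ and $A_i'$ be the transfer matrices of these intervals at times $0$ and $t$. Lemma \ref{lem:coarse} and shift invariance give $\E\|A_i'-A_i\|\le CR^{-50}$. Proposition \ref{prop:growth} gives $\E\|A_i^{-1}\|=\E\|A_i\|\le C$.

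Write $A_i'=(I+E_i)A_i$ and $\psi_i=A_i\cdots A_1e_0$. With probability at least $1-CR^{-10}$,
\[
\|E_i\|\le R^{-24},\qquad
\|A_j\cdots A_{i+1}\|\le R^8\frac{\|\psi_j\|}{\|\psi_i\|}\qquad\text{for all }1\le i\le j\le n .
\]
The first bound is Markov's inequality for the two factors of $E_i=(A_i'-A_i)A_i^{-1}$, and the second is \eqref{transv}. Let $\mathsf T=T(x_2,0)$ and $\mathsf T'=T_t(x_2,0)$. By \eqref{transv} we may also assume that $\|A_1\|\le R^8\|\psi_1\|$. Expand $\mathsf T'=\prod(I+E_i)A_i$. The ratios of norms telescope, so a term with $k$ factors $E_i$ has norm at most $R^{8-16k}\|\psi_n\|$. Therefore
\begin{equation}\label{close}
\|\mathsf T'-\mathsf T\|\le R^8\big((1+R^{-16})^n-1\big)\|\mathsf T\|\le CR^{-5}\|\mathsf T\|
\end{equation}
with probability at least $1-CR^{-10}$. The variables $\log\|\mathsf T\|$ and $\log\|\mathsf T'\|$ have $L^2$ norm at most $CR^3$. So by \eqref{close} and the Cauchy--Schwarz inequality,
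\begin{equation}\label{frozen}
\sup_{z\in D}\E\big|\log\|\mathsf T'\|-\log\|\mathsf T\|\big|\le CR^{-2}.
\end{equation}

We still have to account for the boundary conditions in $d_2$, which change with time. We claim that $\log|d_2|-\log\|\mathsf T\|$ is tame. As in \eqref{rankone}, $\mathsf T$ is a sum of two rank one matrices with norms $e^{H(x_2)+\alpha_0}$ and $e^{\tilde H(x_2)+\alpha_0}$. By \eqref{lowtail} and its mirror image, $\log\|\mathsf T\|-H(x_2)-\alpha_0$ is negligible. So the claim follows from Lemma \ref{lem:tame}. The same holds at time $t$, and thus
\[
\log|d_2'/d_2|=\log\|\mathsf T'\|-\log\|\mathsf T\|+X_2
\]
with $X_2$ tame. Insert this into the left side of the last display in the proof of Proposition \ref{prop:move}, and bound the contribution of $X_2$ by \eqref{tame}. This gives
\[
cR^3\le CR^4\sup_{z\in D}\E\big|\log\|\mathsf T'\|-\log\|\mathsf T\|\big|+(\log t)^C ,
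\]
which contradicts \eqref{frozen} for large $C_4$ and $t$. We conclude that
\[
W(\ell,t)>t^{2/3}R^{-302}\ge\ell R^{-200}\qquad\text{for }\ell=\lfloor t^{2/3}R^{-102}\rfloor .
\]
This completes the proofs of Theorems \ref{thm:1} and \ref{thm:2}.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Aggarwal, A. (2025a). Asymptotic scattering relation for the Toda lattice. Preprint.
\item Aggarwal, A. (2025b). Effective velocities in the Toda lattice. Preprint.
\item Angelopoulos, Y., Killip, R. and Visan, M. (2020). Invariant measures for integrable spin chains and an integrable discrete nonlinear Schr\"odinger equation. \emph{SIAM J. Math. Anal.} 52. arXiv:1807.08801.
\item von Bahr, B. and Esseen, C.-G. (1965). Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.} 36.
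\item Bastianello, A., Krajnik, \v Z. and Ilievski, E. (2024). Landau--Lifschitz magnets: exact thermodynamics and transport. \emph{Phys. Rev. Lett.} 133.
\item Bulchandani, V., Gopalakrishnan, S. and Ilievski, E. (2021). Superdiffusion in spin chains. \emph{J. Stat. Mech.} 084001.
\item Craig, W. and Simon, B. (1983). Subharmonicity of the Lyaponov index. \emph{Duke Math. J.} 50.
\item Das, A., Kulkarni, M., Spohn, H. and Dhar, A. (2019). Kardar--Parisi--Zhang scaling for an integrable lattice Landau--Lifshitz spin chain. \emph{Phys. Rev. E} 100.
\item De Nardis, J., Gopalakrishnan, S., Ilievski, E. and Vasseur, R. (2020). Superdiffusion from emergent classical solitons in quantum spin chains. \emph{Phys. Rev. Lett.} 125.
\item Doyon, B. (2022). Diffusion and superdiffusion from hydrodynamic projections. \emph{J. Stat. Phys.} 186.
\item El, G. and Kamchatnov, A. (2005). Kinetic equation for a dense soliton gas. \emph{Phys. Rev. Lett.} 95.
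\item Faddeev, L. and Takhtajan, L. (1987). \emph{Hamiltonian Methods in the Theory of Solitons.} Springer.
\item Goldstein, M. and Schlag, W. (2001). H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. \emph{Ann. of Math.} 154.
\item Gopalakrishnan, S. and Vasseur, R. (2019). Kinetic theory of spin diffusion and superdiffusion in XXZ spin chains. \emph{Phys. Rev. Lett.} 122.
\item Ilievski, E., De Nardis, J., Gopalakrishnan, S., Vasseur, R. and Ware, B. (2021). Superuniversality of superdiffusion. \emph{Phys. Rev. X} 11.
\item Ilievski, E., De Nardis, J., Medenjak, M. and Prosen, T. (2018). Superdiffusion in one-dimensional quantum lattice models. \emph{Phys. Rev. Lett.} 121.
\item Ishimori, Y. (1982). An integrable classical spin chain. \emph{J. Phys. Soc. Japan} 51.
\item Krajnik, \v Z. and Prosen, T. (2020). Kardar--Parisi--Zhang physics in integrable rotationally symmetric dynamics on discrete space-time lattice. \emph{J. Stat. Phys.} 179.
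\item Ljubotina, M., \v Znidari\v c, M. and Prosen, T. (2017). Spin diffusion from an inhomogeneous quench in an integrable system. \emph{Nature Commun.} 8.
\item Prosen, T. and \v Zunkovi\v c, B. (2013). Macroscopic diffusive transport in a microscopically integrable Hamiltonian system. \emph{Phys. Rev. Lett.} 111.
\item Valk\'o, B. and Vir\'ag, B. (2009). Continuum limits of random matrices and the Brownian carousel. \emph{Invent. Math.} 177.
\item Valk\'o, B. and Vir\'ag, B. (2017). The Sine$_\beta$ operator. \emph{Invent. Math.} 209. arXiv:1604.04381.
\item Wei, D. et al. (2022). Quantum gas microscopy of Kardar--Parisi--Zhang superdiffusion. \emph{Science} 376.
\end{list}

\end{document}
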